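\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{The sharp remainder in Weyl's law\\ for coefficients of bounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the eigenvalues of a uniformly elliptic operator in
divergence form obey Weyl's law with the sharp remainder $O(\lambda^{d-1})$
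whenever its coefficients have bounded variation. In general the remainder is
controlled by the $L^1$ modulus of continuity of the coefficients, and this
estimate is optimal for $d\ge3$. As applications we treat Lipschitz Riemannian
metrics, composite media and Schr\"odinger operators with Lipschitz potentials.
\end{abstract}

\section{Introduction}

Many media which carry waves are far from smooth, for instance laminates,
other composites, and membranes of uneven thickness. Their eigenfrequencies
$\lambda$ are determined by an equation
$-\operatorname{div}(a\nabla u)=\lambda^2\rho u$ whose coefficients have kinks
and jumps. The same equation describes the Laplacian of a rough Riemannian
metric. The basic spectral quantity is the number $N(\lambda)$ of
eigenfrequencies below $\lambda$.

Suppose first that everything is smooth. On a closed manifold of dimension $d$
one then has
\begin{equation}\label{sharp}
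N(\lambda)=\cW\lambda^d+O(\lambda^{d-1}),
\end{equation}
where $\cW\lambda^d$ is the classical phase space volume. This is due to
Levitan, Avakumovi\'c and H\"ormander \cite{Le,Av,Ho}; for smooth boundaries
see \cite{Se}. The round sphere shows that the order of the remainder cannot be
improved. The leading term is much more robust: it is correct for bounded
measurable coefficients \cite{BS}.

How much smoothness the remainder in \eqref{sharp} needs is an old question.
Zielinski \cite{Zi} proved \eqref{sharp} for coefficients with Lipschitz first
derivatives, and Ivrii \cite{Iv} for H\"older continuous first derivatives.
The best result we know is that of Bronstein and Ivrii \cite{BI}, who require
the first derivatives to have the modulus of continuity
$|\log|x-y||^{-1}$; see also \cite{Iv2,Mi}. To our knowledge the question has
remained open for Lipschitz coefficients, and even for $C^1$ ones. Here we show
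that bounded variation is enough.

Our starting point is the method of Exner, Linde and Weidl \cite{ELW}, which
builds on the dimension lifting of Laptev and Weidl \cite{LW}. One singles out
a coordinate, regards the transverse part of the operator as an
operator-valued potential, and applies a one-dimensional estimate which asks
nothing of the regularity of that potential. In \cite{ELW} this gives upper
bounds on eigenvalue moments in wave guides. We show that it gives two-sided
bounds on the counting function, provided the coordinate is chosen locally in
momentum space.

\section{Preliminaries on counting eigenvalues}\label{SecPre}

This section collects the auxiliary material. For a Hermitian matrix or a
quadratic form $X$, let $\nu(X)$ be the maximal dimension of a subspace on
which $X$ is negative definite. This number decreases when $X$ increases. A
perturbation of rank $k$, or a restriction to a subspace of codimension $k$,
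changes it by at most $k$. For Hermitian matrices $X,Y$, a square matrix $S$
and any matrix $G$ we have
\begin{align}
&\nu(X)-\dim\ker S\le\nu(S^*XS)\le\nu(X),\label{cong}\\
&\nu(X+Y)\le\nu(X)+\nu(Y),\label{fan}\\
&\nu(X-GG^*)=\nu(X)+\nu(1-G^*X^{-1}G)\quad\text{if $X$ is invertible}.\label{bs}
\end{align}
The last identity is the Birman--Schwinger principle. It follows by taking the
two Schur complements of
$\left(\begin{smallmatrix}X&G\\G^*&1\end{smallmatrix}\right)$.

The operator-valued Lieb--Thirring inequality used in \cite{ELW} bounds the
moments of order $\gamma\ge1/2$ of the negative eigenvalues of
$-d^2/dx^2-W(x)$ by a multiple of $\int\tr W^{\gamma+1/2}dx$. No such bound
holds for $\gamma=0$. We replace it by an almost exact formula for a first
order difference operator.

Let $n$ be odd, and let $(\tau u)_x=u_{x+1}$ be the shift on
$\ell^2(\Z/n\Z;\mathbb C^\ell)$. Then $\tau+1$ is invertible and
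\[
J=-i(\tau-1)(\tau+1)^{-1}
\]
is the Fourier multiplier with the symbol $\tan(\xi/2)$. Put
$\varphi(t)=\frac12+\frac1\pi\arctan t$. This is the fraction of those
$\xi\in(-\pi,\pi)$ for which $\pm\tan(\xi/2)<t$.

\begin{Lemma}\label{Lem1d}
Let $W$ be the multiplication by arbitrary Hermitian $\ell\times\ell$ matrices
$W_x$, $x\in\Z/n\Z$. Then
\[
\Big|\nu(\pm J-W)-\sum_x\tr\varphi(W_x)\Big|\le\frac\ell2 .
\]
\end{Lemma}

The lemma is a discrete relative of Boole's identity for the Hilbert transform
\cite{Bo}. Its proof, given in Sec.~\ref{Sec1d}, uses matrix Pr\"ufer phases as
in \cite{At}.

\section{Statement of the result}

Let $d\ge2$ and let $\Omega\subset\R^d$ be a bounded Lipschitz domain. Consider
a measurable function $a$ with values in the real symmetric $d\times d$
matrices and a measurable real function $\rho$ such that, for some
$\kappa\ge1$,
\begin{equation}\label{ell}
\kappa^{-1}\le a(x)\le\kappa,\qquad\kappa^{-1}\le\rho(x)\le\kappa .
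\end{equation}
Fix a closed subspace $\mathcal D$ with
$H^1_0(\Omega)\subset\mathcal D\subset H^1(\Omega)$. This covers Dirichlet,
Neumann and mixed boundary conditions. The counting function is
$N(\lambda)=\nu(q_\lambda)$, where
\[
q_\lambda[u]=\int_\Omega\big(a\nabla u\cdot\nabla\bar u-\lambda^2\rho|u|^2\big)\,dx,
\qquad u\in\mathcal D .
\]
The Weyl coefficient is
\[
\cW=L^\cl_{0,d}\int_\Omega\frac{\rho^{d/2}}{\sqrt{\det a}}\,dx,\qquad
L^\cl_{0,d}=\frac{|\{\xi\in\R^d:|\xi|<1\}|}{(2\pi)^d}.
\]
We extend $a$ and $\rho$ by $1$ outside $\Omega$ and measure their regularity by
\begin{equation}\label{mod}
\omega(t)=t+\sup_{|y|\le t}\int\big(|a(x+y)-a(x)|+|\rho(x+y)-\rho(x)|\big)\,dx .
\end{equation}
This function is increasing, tends to zero as $t\to0$, and satisfies
$\omega(2t)\le2\omega(t)$. If $a$ and $\rho$ belong to $BV(\Omega)$, then the
extensions have finite total variation and $\omega(t)\le Ct$; see \cite{AFP}.
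Our main result is the following.

\begin{Theorem}\label{Main}
There is a constant $C$, depending only on $\Omega$ and $\kappa$, such that
\begin{equation}\label{main}
\big|N(\lambda)-\cW\lambda^d\big|\le C\lambda^d\,\omega(1/\lambda)
\qquad\text{for all }\lambda\ge1 .
\end{equation}
In particular, \eqref{sharp} holds if $a$ and $\rho$ have bounded variation.
\end{Theorem}

The proof is postponed to Sec.~\ref{SecProof}. We first look at some
particular cases.

\section{Examples}

\subsection{Manifolds with a rough metric}

Let $M$ be a compact smooth manifold of dimension $d\ge2$, with or without
boundary. Let $g$ be a measurable Riemannian metric which lies between two
smooth ones and has bounded variation in local coordinates. Take a smooth
triangulation of $M$ \cite{Mu}. On each simplex the Laplace--Beltrami operator
has the above form, with the coefficients $\rho=\sqrt{\det g}$ and
$a=\rho g^{-1}$ of bounded variation. Dirichlet--Neumann bracketing and
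Theorem~\ref{Main} give the following.

\begin{Corollary}\label{CorMan}
The number of eigenvalues of $-\Delta_g$ below $\lambda^2$, with Dirichlet or
Neumann conditions if $\partial M\ne\emptyset$, equals
\[
L^\cl_{0,d}\operatorname{vol}_g(M)\,\lambda^d+O(\lambda^{d-1}).
\]
This applies in particular to every Lipschitz metric.
\end{Corollary}

\subsection{Composite and H\"older continuous media}

The indicator function of a set has bounded variation if and only if the set
has finite perimeter. For coefficients which are H\"older continuous of order
$s$ one has $\omega(t)\le Ct^s$ for $t\le1$. Hence:

\begin{Corollary}\label{CorComp}
Suppose that $\Omega$ is a finite disjoint union of sets of finite perimeter, on
each of which $a$ and $\rho$ are H\"older continuous of order $s\in(0,1]$. Then
$N(\lambda)=\cW\lambda^d+O(\lambda^{d-s})$.
\end{Corollary}

No condition is imposed on the way in which the interfaces meet each other or
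the boundary.

\subsection{Schr\"odinger operators with Lipschitz potentials}

Since \eqref{main} is uniform in the coefficients, it can be applied on many
scales at once.

\begin{Corollary}\label{CorSchr}
Let $d\ge3$ and let $V:\R^d\to\R$ be Lipschitz continuous, with $\{V>0\}$
bounded. Then, as $h\to0$,
\[
\nu(-h^2\Delta-V)=L^\cl_{0,d}\,h^{-d}\int V_+^{d/2}\,dx+O(h^{1-d}).
\]
\end{Corollary}

\begin{proof}
Take a cube $Q_0\supset\{V>0\}$. Its exterior contributes no negative
eigenvalues, even with Neumann conditions. Subdivide $Q_0$ dyadically, and stop
at a cube $Q$ of side $l$ as soon as $\inf_QV\ge l$ or $l\le h^{2/3}$. The
parent of such a cube was subdivided, so $\sup_QV\le Cl$ and $2l>h^{2/3}$.

If $l>h^{2/3}$, rescale $Q$ to the unit cube and apply Theorem~\ref{Main} with
$a=1$, $\rho=V/l$ and $\lambda=l^{3/2}/h$. The Lipschitz constant of $\rho$ is
at most that of $V$. Hence the Dirichlet and Neumann counts on $Q$ differ from
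their Weyl term by at most $Ch^{1-d}l^{3(d-1)/2}$, which is at most
$Ch^{1-d}|Q|$ because $d\ge3$.

If $l\le h^{2/3}$, then $V\le Ch^2l^{-2}$ on $Q$. Both counts and the Weyl term
are then bounded by a constant, and $h^{1-d}|Q|\ge ch^{1-d/3}\ge c$. Summing
over $Q$ and bracketing proves the claim.
\end{proof}

\section{Discussion of the results}

We now compare these statements with earlier ones and test their accuracy.

\subsection{Coefficients with continuous derivatives}

The papers \cite{Zi,Iv,BI,Mi} regularize the coefficients and study the
propagation of waves for the regularized operator. They cover operators of
higher order, which we do not treat. For second order operators in divergence
form, Theorem~\ref{Main} replaces their condition on the modulus of continuity
of $\nabla a$ by the condition that $\nabla a$ is a finite measure. Below their
threshold the estimates known to us lose at least a logarithm against
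Corollary~\ref{CorComp}. Likewise, the sharp remainder in
Corollary~\ref{CorSchr} was obtained in \cite{Mi2} for potentials with a
H\"older continuous gradient.

The point of the theorem is the class of coefficients, and it is new already
on a torus. We include a Lipschitz boundary because it acts like one more
jump of the coefficients. For the Laplacian on rough domains see
\cite{Co,NS,FL}.

\subsection{Optimality}

The next example shows that \eqref{main} gives the correct order, and that
\eqref{sharp} does not follow from $\omega(t)=O(t^s)$ for any $s<1$.

\begin{Proposition}
Let $d\ge3$, $0<s<1$, $\Omega=(0,1)^d$ and $a=1$. There is a density $\rho$
with values in $\{1,2,3\}$ such that $\omega(t)\le Ct^s$ for $t\le1$ and
\[
\liminf_{\lambda\to\infty}\lambda^{s-d}\big(N(\lambda)-\cW\lambda^d\big)<0 .
\]
\end{Proposition}

\begin{proof}
Put $\delta_k=\delta^{2^k}$ with a small $\delta>0$. Choose disjoint slabs
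$G_k=\{x\in\Omega:x_1\in I_k\}$, where $|I_k|\in[\delta_k^s,3\delta_k^s]$ is an
even multiple of $\delta_k$. In $G_k$ let $\rho$ take the values $1$ and $3$
alternately on layers of width $\delta_k$. Elsewhere put $\rho=2$. Then for
$t\le1$
\[
\omega(t)\le Ct+C\sum_j\delta_j^s\min(1,t/\delta_j)\le C't^s .
\]
Let $\rho_k$ be $\rho$ with its values on $G_k$ replaced by $2$, and let
$\cW_k$ be its Weyl coefficient. Since $t^{d/2}$ is strictly convex,
$\cW\ge\cW_k+c\delta_k^s$.

Take $\lambda=\varepsilon/\delta_k$ with a fixed $\varepsilon\le1/2$. The
function $\rho-\rho_k$ has a primitive in $x_1$ which is bounded by $\delta_k$
and vanishes outside $G_k$. An integration by parts gives
\[
\lambda^2\int(\rho-\rho_k)|u|^2\le\varepsilon\int_{G_k}\big(|\nabla u|^2+\lambda^2|u|^2\big).
\]
So $N(\lambda)$ is at most the counting function of the coefficients
$1-\varepsilon1_{G_k}$ and $\rho_k+\varepsilon1_{G_k}$. In the above bound for
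their modulus the term $j=k$ is absent, so the modulus at $t=1/\lambda$ is
$o(\delta_k^s)$ as $k\to\infty$. Theorem~\ref{Main} yields
$N(\lambda)\le\lambda^d(\cW_k+C\varepsilon\delta_k^s+o(\delta_k^s))$. It
remains to choose $\varepsilon$ small.
\end{proof}

\subsection{General considerations}

Our method gives no second term in the asymptotics and no explicit constant.
The example above is discontinuous, and we do not know whether the exponent in
Corollary~\ref{CorComp} is optimal for H\"older continuous coefficients.

The following picture explains the proof. Slicing along a fixed coordinate
works well except at momenta where the velocity is perpendicular to that
coordinate. At each point of the surface $a\xi\cdot\xi=\lambda^2\rho$, however,
some coordinate is good. We deform this surface into one which does not depend
on $x$, moving one small piece at a time. Each step is compared with a model to
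which Lemma~\ref{Lem1d} applies, by rotating the direct sum of the two
operators. Such rotations are familiar from excision arguments in index theory
\cite{Bu}. The use of \eqref{bs} in Sec.~\ref{SecConst} is in the spirit of
estimates on the spectral shift function \cite{Pu}.

\section{Proof of Theorem \ref{Main}}\label{SecProof}

After proving Lemma~\ref{Lem1d} we establish a Weyl law for matrices on a
lattice. We then transfer it to the torus, and finally to $\Omega$.

\subsection{The one-dimensional formula}\label{Sec1d}

\begin{proof}[Proof of Lemma \ref{Lem1d}]
The reflection $x\mapsto-x$ turns $J$ into $-J$, so we take the plus sign. With
$u=(\tau+1)f$, the equation $(J-W)u=\mu u$ becomes
\[
f_{x+1}=U_x(\mu)f_x,\qquad
U_x(\mu)=\frac{1+i(W_x+\mu)}{1-i(W_x+\mu)}=e^{2i\arctan(W_x+\mu)} .
\]
Hence the multiplicity of $\mu$ as an eigenvalue of $J-W$ is
$\dim\ker(U(\mu)-1)$, where $U=U_n\cdots U_1$ is unitary. The matrix
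$-iU^{-1}U'$ is a sum of unitary conjugates of the positive definite matrices
$2(1+(W_x+\mu)^2)^{-1}$. Therefore the eigenvalues of $U(\mu)$ can be written as
$e^{i\theta_1(\mu)},\dots,e^{i\theta_\ell(\mu)}$ with analytic, strictly
increasing phases, and
\[
\sum_k\big(\theta_k(0)-\theta_k(-\infty)\big)
=\int_{-\infty}^0\tr(-iU^{-1}U')\,d\mu=2\pi\sum_x\tr\varphi(W_x).
\]
Since $n$ is odd, $U(-\infty)=-1$, so each $\theta_k(-\infty)$ is an odd
multiple of $\pi$. The number of $\mu<0$ with $\theta_k(\mu)\in2\pi\Z$ thus
differs from $(\theta_k(0)-\theta_k(-\infty))/2\pi$ by at most $1/2$. Now sum
over $k$.
\end{proof}

\subsection{Symbols on a lattice and lifting}

Let $\Lambda=(\Z/n\Z)^d$ with $n$ odd. We write $\langle z\rangle=1+|z|$, where
distances are taken modulo $n$. For a matrix $B$ put
$|B|_1=\sum_{x,y}|B_{xy}|$, and let $|B|_\infty$ be the largest of the absolute
row and column sums. The trace norm of $B$ is at most $|B|_1$, and both
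$|AB|_1$ and $|BA|_1$ are at most $|A|_\infty|B|_1$. If $B$ is Hermitian, the
diagonal matrix $w$ with the entries $w_x=\sum_y|B_{xy}|$ satisfies
\begin{equation}\label{diag}
-w\le B\le w,\qquad\tr w=|B|_1 .
\end{equation}

Fix a compact convex set $\cV$ of parameters in a Euclidean space, and let
$T=(\R/2\pi\Z)^d$. A \emph{symbol} is a smooth function $b(\xi,v)$ on
$T\times\cV$. For fixed $v$ it defines a Fourier multiplier $b(p,v)$ on
$\ell^2(\Lambda)$, with the entries
\[
b(p,v)_{xy}=n^{-d}\sum_{\xi\in\frac{2\pi}n\Lambda}b(\xi,v)e^{i\xi\cdot(x-y)} .
\]
These are periodized Fourier coefficients of a smooth function. Therefore
\begin{equation}\label{decay}
|b(p,v)_{xy}|\le\frac C{\langle x-y\rangle^{d+2}},\qquad
|b(p,v)_{xy}-b(p,v')_{xy}|\le\frac{C|v-v'|}{\langle x-y\rangle^{d+2}} .
\end{equation}
For a field $(v_x)_{x\in\Lambda}$ with values in $\cV$ we set
\[
\Op(b)_{xy}=b(p,v_x)_{xy},\qquad
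\Theta=n^{d-1}+\sum_{|x-y|=1}|v_x-v_y| .
\]
Until the end of Sec.~\ref{SecMove}, constants may depend on the symbols, but
not on $n$ or on the field. We write $A\simeq B$ if $|A-B|_1\le C\Theta$, and
$\re A=(A+A^*)/2$.

Since $\sum_x|v_{x+z}-v_x|\le C|z|\Theta$, we have
$\sum_{x,y}\langle x-y\rangle^{-d-2}|v_x-v_y|\le C\Theta$. Together with
\eqref{decay} this gives
\begin{equation}\label{calc}
|\Op(b)|_\infty\le C,\qquad\Op(b)^*\simeq\Op(b^*),\qquad
\Op(b)\Op(c)\simeq\Op(bc),
\end{equation}
also for matrix-valued symbols. Indeed, the $(x,y)$ entry of the first
difference is $b^*(p,v_y)_{xy}-b^*(p,v_x)_{xy}$. The $(x,z)$ entry of the
second one is
\[
\sum_yb(p,v_x)_{xy}\big(c(p,v_y)_{yz}-c(p,v_x)_{yz}\big).
\]

A \emph{model} in the direction $j$ is a function
\[
m(\xi,v)=\pm\tan(\xi_j/2)-k(\xi,v),
\]
where $k$ is a real symbol which does not depend on $\xi_j$. We put
$\Op(m)=\pm J_j-\Op(k)$, where $J_j$ is $J$ acting in the variable $x_j$. For a
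real symbol or a model $F$ let
\[
\nu^\cl(F)=\sum_{x\in\Lambda}\frac{|\{\xi\in T:F(\xi,v_x)<0\}|}{(2\pi)^d}.
\]
We call $F$ \emph{stable} if there is a constant $C$ such that
\[
|\nu(A)-\nu^\cl(F)|\le C\big(\Theta+|A-\Op(F)|_1\big)
\]
for all odd $n$, all fields and all Hermitian matrices $A$. The following lemma
is the lifting step.

\begin{Lemma}\label{LemModel}
Every model is stable.
\end{Lemma}

\begin{proof}
Let $K=\re\Op(k)\simeq\Op(k)$. By \eqref{diag}, $A$ lies between
$\pm J_j-K-w$ and $\pm J_j-K+w$, where $w\ge0$ is diagonal and
$\tr w\le C\Theta+|A-\Op(m)|_1$. Since $k$ does not depend on $\xi_j$, the
matrices $K+w$ and $K-w$ are diagonal in $x_j$. They are thus potentials on
$\Z/n\Z$ whose values are matrices of size $\ell=n^{d-1}$ acting in the
transverse variables. Lemma~\ref{Lem1d} gives
\[
\tr\varphi(K-w)-\tfrac12n^{d-1}\le\nu(A)\le\tr\varphi(K+w)+\tfrac12n^{d-1}.
\]
Adding $w$ raises every eigenvalue, in total by $\tr w$, and
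$0<\varphi'\le1/\pi$. So both traces differ from $\tr\varphi(K)$ by at most
$\tr w$.

The function $\varphi$ is analytic for $|\operatorname{Im}z|<1$, and
$\|K\|\le C$. Fix a contour in this strip which encloses the spectrum of $K$
and the range of $k$ at a distance of at least $1/2$. By \eqref{calc},
$(K-z)\Op((k-z)^{-1})\simeq1$ uniformly on the contour. Hence
$(K-z)^{-1}-\Op((k-z)^{-1})$ has trace norm at most $C\Theta$. Cauchy's formula
yields
\[
\tr\varphi(K)=\tr\Op(\varphi(k))+O(\Theta)
=\sum_xn^{-d}\sum_\xi\varphi(k(\xi,v_x))+O(\Theta).
\]
Replacing the Riemann sums over $\xi$ by integrals costs $O(n^{d-1})$ and
produces $\nu^\cl(m)$.
\end{proof}

\subsection{Constant coefficients}\label{SecConst}

We call a real symbol $F$ \emph{regular} if at each of its zeros
$\xi\in(-\pi,\pi)^d$ and $\nabla_\xi F\ne0$.

\begin{Lemma}\label{LemConst}
A regular symbol which does not depend on $v$ is stable.
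\end{Lemma}

\begin{proof}
The zero set of $F$ is a compact smooth hypersurface, so counting lattice
points gives $\nu(F(p))=\nu^\cl(F)+O(n^{d-1})$. We claim that for diagonal
$w\ge0$
\begin{equation}\label{const}
\nu(F(p)-w)\le\nu^\cl(F)+C(n^{d-1}+\tr w).
\end{equation}
The matching lower bound for $\nu(F(p)+w)$ follows from \eqref{const} applied
to $-F$, because $n^d-\nu(F(p)+w)\le\nu(-F(p)-w-n^{-d})$. By \eqref{diag} the
two bounds prove the lemma.

Near each zero of $F$ the implicit function theorem gives $F=em$, with a smooth
$e>0$ and a model $m$. Choose finitely many smooth real functions
$\theta_1,\dots,\theta_r$, supported in such neighbourhoods, with
$\sum\theta_\alpha^2=1$ near the zero set. Put
$\chi_\alpha=\theta_\alpha e_\alpha^{-1/2}$ and
$\chi_0=(1-\sum\theta_\alpha^2)/F$. These functions are smooth, and
\[
\frac1F=\chi_0+\sum_{\alpha=1}^r\frac{\chi_\alpha^2}{m_\alpha}
\]
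away from the zeros of $F$ and of the $m_\alpha$. Each $m_\alpha$ vanishes at
no more than $n^{d-1}$ lattice momenta, so $F$ vanishes at $O(n^{d-1})$ of them.
Let $X$ and $X_\alpha$ be the multipliers $F(p)$ and $m_\alpha(p)$ with their
zero eigenvalues replaced by $1$. Up to a matrix of rank $O(n^{d-1})$ we then
have
$X^{-1}=\chi_0(p)+\sum_\alpha\chi_\alpha(p)X_\alpha^{-1}\chi_\alpha(p)$.

Put $G=\sqrt{(r+1)w}$ and $G_\alpha=\chi_\alpha(p)G$. By \eqref{bs} and
\eqref{fan},
\begin{align*}
\nu(X-w)-\nu(X)&=\nu(1-w^{1/2}X^{-1}w^{1/2})\\
&\le\nu(1-G\chi_0(p)G)+\sum_{\alpha=1}^r\nu(1-G_\alpha^*X_\alpha^{-1}G_\alpha)+Cn^{d-1}.
\end{align*}
The first term is at most the trace norm of $G\chi_0(p)G$, hence at most
$C\tr w$. By \eqref{bs} again, the term with index $\alpha$ equals
$\nu(X_\alpha-G_\alpha G_\alpha^*)-\nu(X_\alpha)$. Now
$|G_\alpha G_\alpha^*|_1\le C\tr w$, and $X_\alpha-m_\alpha(p)$ has rank at most
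$n^{d-1}$. Lemma~\ref{LemModel}, with a constant field, bounds this term by
$C(n^{d-1}+\tr w)$. This proves \eqref{const}.
\end{proof}

\subsection{Moving the zero set}\label{SecMove}

\begin{Lemma}\label{LemTransfer}
Let $F_0,F_1$ be real symbols, and let $m_0,m_1$ be models with the same
direction $j$ and the same sign. Let $\sigma$ be a symbol with values in the
invertible real $2\times2$ matrices, whose second row is $(0,1)$ for
$\xi_j=\pi$. Suppose that for $\xi_j\ne\pi$
\begin{equation}\label{swap}
\sigma^*\diag(F_1,m_0)\,\sigma=\diag(F_0,m_1).
\end{equation}
If $F_0$ is stable, then so is $F_1$.
\end{Lemma}

\begin{proof}
We can write $\sigma=1+\diag(1,1+e^{i\xi_j})\beta$ with a symbol $\beta$. On
$\ell^2(\Lambda)\oplus\ell^2(\Lambda)$ put
\[
E=1\oplus(1+\tau_j),\qquad P=\Op(\beta),\qquad S=1+EP,\qquad
\mathcal J=0\oplus(\pm J_j),
\]
where $\tau_j$ is the shift in $x_j$. By \eqref{calc}, $S\simeq\Op(\sigma)$ and
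$\Op(\sigma^{-1})S\simeq1$. The matrix $1-\Op(\sigma^{-1})S$ is the identity on
$\ker S$ and has trace norm at most $C\Theta$. Hence $\dim\ker S\le C\Theta$.

The operator $\mathcal J$ is not given by a smooth symbol, but $\mathcal JE$ is,
because $J_j(1+\tau_j)=-i(\tau_j-1)$. So \eqref{calc} applies to every term on
the right side of
\[
S^*\mathcal JS-\mathcal J=(\mathcal JE)P+P^*(\mathcal JE)^*+P^*E^*(\mathcal JE)P .
\]
Together with \eqref{swap} this shows that
\[
S^*\big(\Op(F_1)\oplus\Op(m_0)\big)S\simeq\Op(F_0)\oplus\Op(m_1).
\]

Let $A$ be Hermitian, and put $\Theta'=\Theta+|A-\Op(F_1)|_1$ and
$Y=A\oplus\re\Op(m_0)$. By \eqref{diag}, the matrix $S^*YS$ lies between the
two matrices
\[
\big(\re\Op(F_0)\pm w_1\big)\oplus\big(\re\Op(m_1)\pm w_2\big),
\]
where $w_1,w_2\ge0$ are diagonal with traces $O(\Theta')$. Since $F_0$ and
$m_1$ are stable, $\nu(S^*YS)=\nu^\cl(F_0)+\nu^\cl(m_1)+O(\Theta')$. By
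\eqref{cong} and the stability of $m_0$, the left side equals
$\nu(A)+\nu^\cl(m_0)+O(\Theta)$. Finally, \eqref{swap} and Sylvester's law of
inertia give
$\nu^\cl(F_0)+\nu^\cl(m_1)=\nu^\cl(F_1)+\nu^\cl(m_0)$. Thus
$\nu(A)=\nu^\cl(F_1)+O(\Theta')$.
\end{proof}

\begin{Proposition}\label{PropLattice}
Every regular symbol is stable.
\end{Proposition}

\begin{proof}
Let $F$ be regular. Every point of $T\times\cV$ has a compact neighbourhood $K$
of one of the following two kinds.
\begin{enumerate}
\item[(i)] $F\ne0$ on $K$.
\item[(ii)] $K=I_1\times K'$, where $I_1$ is an interval in some variable
$\xi_j$ and $K'$ is a set in the remaining variables, denoted by $y$. Moreover,
there are a compact interval $I\subset(-\pi,\pi)$ with $I_1$ in its interior
and a compact neighbourhood $K''$ of $K'$ such that $\pm\partial_{\xi_j}F>0$ on
$I\times K''$, and $F(\cdot,y)$ has opposite signs at the ends of $I_1$ for all
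$y\in K''$.
\end{enumerate}
Both properties persist under $C^1$-small changes of $F$.

Let $F_0,F_1$ be real symbols which are $C^1$-close to $F$ and agree outside
$K$. We construct $\sigma$ as in Lemma~\ref{LemTransfer}. In case (i) take any
model $m_0=m_1$ and $\sigma=\diag((F_0/F_1)^{1/2},1)$, with the quotient
understood as $1$ outside $K$.

In case (ii), for $y\in K''$ the function $F_i(\cdot,y)$ has exactly one zero
$z_i(y)$ in $I$. It lies in $I_1$ and depends smoothly on $y$, and $z_0=z_1$
outside $K'$. Let $\zeta(y)\in[0,1]$ be smooth, supported in the interior of
$K''$, and equal to $1$ on an open set $U'\supset K'$. Replace $z_i$ by
$\zeta z_i+(1-\zeta)z_*$ with a fixed $z_*\in I_1$, and define the models
\[
m_i=\pm\big(\tan(\xi_j/2)-\tan(z_i(y)/2)\big).
\]
On $U=\operatorname{int}I\times U'$ we have $F_i=e_im_i$ with smooth $e_i>0$.
Outside $K$ we have $m_1=rm_0$ with a smooth $r>0$. Indeed, $r=1$ for
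$y\notin K'$, and for $\xi_j\notin I_1$ the two models have the same sign. The
quotient $r$ is smooth at $\xi_j=\pi$ and equals $1$ there. On $U\setminus K$
the equality $F_0=F_1$ gives $e_0=re_1$.

Let $\theta$ be smooth, compactly supported in $U$, and equal to $\pi/2$ near
$K$. Put $\sigma=\diag(1,r^{1/2})$ outside $U$, and on $U\setminus K$ put
\[
\sigma=\begin{pmatrix}e_0^{-1/2}&0\\0&1\end{pmatrix}
\begin{pmatrix}\cos\theta&-\sin\theta\\\sin\theta&\cos\theta\end{pmatrix}
\begin{pmatrix}e_0^{1/2}&0\\0&r^{1/2}\end{pmatrix}.
\]
The two definitions agree where $\theta=0$. Outside $U$ the identity
\eqref{swap} is obvious. On $U\setminus K$ it reads
$\sigma^*m_0\diag(e_0,1)\sigma=m_0\diag(e_0,r)$, which is true. Near $K$ we
have
\[
\sigma=\begin{pmatrix}0&-e_1^{-1/2}\\e_0^{1/2}&0\end{pmatrix}.
\]
This formula extends $\sigma$ smoothly over $K$, where it satisfies
\eqref{swap} because $F_i=e_im_i$.

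The roles of $F_0$ and $F_1$ are symmetric. So in both cases $F_0$ is stable if
and only if $F_1$ is.

Now cover $T\times\cV$ by the interiors of finitely many sets $K_\alpha$ as
above, and let $(\phi_\alpha)$ be a subordinate smooth partition of unity. If a
real symbol $\tilde F$ is sufficiently $C^1$-close to $F$, then so are all the
symbols $F+\sum_{\alpha\le k}\phi_\alpha(\tilde F-F)$. Two consecutive ones
agree outside one of the $K_\alpha$. Hence $\tilde F$ is stable if and only if
$F$ is.

Finally, fix $v_*\in\cV$. The regular symbols $F(\xi,(1-t)v_*+tv)$, $0\le
t\le1$, form a continuous path in $C^1$. We have shown that stability is locally
constant along it, and it holds at $t=0$ by Lemma~\ref{LemConst}.
\end{proof}

\subsection{The torus}

\begin{Proposition}\label{PropTorus}
Let $a,\rho$ satisfy \eqref{ell} on $\T=(\R/\Z)^d$. Define $N(\lambda)$, $\cW$
and $\omega$ as before, with $\mathcal D=H^1(\T)$ and with all integrals taken
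over $\T$. Then \eqref{main} holds with a constant which depends only on $d$
and $\kappa$.
\end{Proposition}

\begin{proof}
Put $\mu_0=(8\kappa^2)^{-1/2}$ and choose an odd $n$ with
$\mu_0/3\le\lambda/n\le\mu_0$. After a dilation by $n$ we have
$N(\lambda)=\nu(q)$, where $q$ is the form
\[
q[u]=\langle Zu,cZu\rangle,\qquad Zu=(\nabla u,u),\qquad c=\diag(a,-V),
\]
on the torus $(\R/n\Z)^d$, with $V=(\lambda/n)^2\rho$. The pair $(a,V)$ takes
values in the compact convex set
\[
\cV=\Big\{(a,V):\ \kappa^{-1}\le a\le\kappa,\ \ 
\frac{\mu_0^2}{9\kappa}\le V\le\frac1{8\kappa}\Big\}.
\]
Put $\Theta_0=\lambda^d\omega(1/\lambda)$. As $\lambda\le n\le C\lambda$, we
have $\int|c(z+y)-c(z)|\,dz\le C\langle y\rangle\Theta_0$, and therefore
\begin{equation}\label{osc}
\iint\langle z-z'\rangle^{-d-2}|c(z)-c(z')|\,dz\,dz'\le C\Theta_0 .
\end{equation}
For $x\in\Lambda$ let $v_x\in\cV$ and $c_x$ be the means of $(a,V)$ and $c$ over
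the unit cube centred at $x$. Then $\Theta\le C\Theta_0$.

Choose smooth functions $\psi,\psi_1\ge0$ on $\R^d$ with $\psi^2+\psi_1^2=1$,
such that $\psi=1$ for $|\xi|\le1$ and $\psi=0$ for $|\xi|\ge2$. We use the same
letters for the Fourier multipliers. The function
\[
F(\xi,a,V)=\psi^2(a\xi\cdot\xi-V)+\frac{\psi_1^2}{8\kappa},\qquad\xi\in[-\pi,\pi]^d,
\]
is a regular symbol. Its negative set is the ellipsoid $a\xi\cdot\xi<V$, which
lies in $|\xi|<1/2$. The volume of this ellipsoid is a Lipschitz function on
$\cV$, so \eqref{osc} gives $\nu^\cl(F)=\cW\lambda^d+O(\Theta_0)$.

Let $\mathcal L$ be the space of functions on $(\R/n\Z)^d$ with frequencies in
$(-\pi,\pi)^d$, and let $\Pi$ be the orthogonal projection onto it. Restriction
to $\Lambda$ maps $\mathcal L$ unitarily onto $\ell^2(\Lambda)$. Let
$\delta_x\in\mathcal L$ correspond to the standard basis. If $\phi$ is smooth
and supported in $|\xi|\le3$, then the multiplier $\phi$ is the convolution with
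a function $\check\phi$ satisfying
$|\check\phi(z)|\le C\langle z\rangle^{-d-2}$, and
$\phi\delta_x=\check\phi(\cdot-x)$.

Let $A$ be the matrix of the form
$A[f]=q[\psi f]+(8\kappa)^{-1}\|\psi_1f\|^2$ on $\mathcal L$. If $c$ is replaced
by the constant $c_x$ in the integral defining $A_{xy}$, the result is
$\Op(F)_{xy}$. Hence, by \eqref{osc},
\[
|A-\Op(F)|_1\le C\sum_{x,y}\int
\frac{|c(z)-c_x|}{\langle z-x\rangle^{d+2}\langle z-y\rangle^{d+2}}\,dz
\le C\Theta_0 .
\]
If $A[f]<0$, then $q[\psi f]<0$. So $\nu(q)\ge\nu(A)$, and
Proposition~\ref{PropLattice} gives the lower bound on $N(\lambda)$.

For the upper bound put $\phi_1=\psi$ and $\phi_2=1-\psi_1$. Both are supported
in $|\xi|\le2$. The localization identity
\[
c=\psi c\psi+\psi_1c\psi_1+\tfrac12\sum_{i=1,2}[\phi_i,[\phi_i,c]]
\]
gives
\[
q[u]=q[\psi u]+q[\psi_1u]-\re\langle Du,Zu\rangle,\qquad
D=\sum_{i=1,2}[\phi_i,c]\,\phi_iZ .
\]
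Since $|\xi|\ge1$ on the support of $\psi_1$, we have
$q[\psi_1u]\ge(4\kappa)^{-1}\|Z\psi_1u\|^2$. Let $\chi(\xi)\in[0,1]$ be smooth,
equal to $1$ for $|\xi|\le2$ and supported in $|\xi|\le3$. Then
$\|(1-\chi)Zu\|\le\|Z\psi_1u\|$, so
\[
|\langle Du,(1-\chi)Zu\rangle|\le\frac1{8\kappa}\|Z\psi_1u\|^2+2\kappa\|Du\|^2 .
\]
Moreover $\|Z\psi_1u\|\ge\|\psi_1\Pi u\|$, and $\psi u$, $Du$ and $\chi Zu$
depend only on $\Pi u$. Altogether,
\[
q[u]\ge A[\Pi u]-B[\Pi u],\qquad
B[f]=\re\langle Df,\chi Zf\rangle+2\kappa\|Df\|^2 .
\]
Thus $\nu(q)\le\nu(A-B)$. The kernel of $[\phi_i,c]$ is
$\check\phi_i(z-z')(c(z')-c(z))$, whence
\[
|(D\delta_x)(z)|\le C\int
\frac{|c(z')-c(z)|}{\langle z-z'\rangle^{d+2}\langle z'-x\rangle^{d+2}}\,dz' .
\]
By \eqref{osc}, $\sum_x\int|D\delta_x|\,dz\le C\Theta_0$. Also
$\sum_y(|D\delta_y|+|\chi Z\delta_y|)\le C$ pointwise. It follows that
$|B|_1\le C\Theta_0$, and Proposition~\ref{PropLattice} gives the upper bound.
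\end{proof}

\subsection{The boundary}

After a dilation and a translation we may assume that $\overline\Omega$ lies in
the interior of the unit cube, and we regard it as a subset of $\T$. Put
$\Omega'=\T\setminus\overline\Omega$. For an open set $G\subset\T$, let
$\nu_D(G;a,V)$ and $\nu_N(G;a,V)$ be the values of $\nu$ for the form
$\int_G(a\nabla u\cdot\nabla\bar u-V|u|^2)$ on $H^1_0(G)$ and on $H^1(G)$. For
$G=\T$ we drop the subscript. The layer
\[
\Sigma=\{x\in\T:\dist(x,\partial\Omega)<2/\lambda\}
\]
has measure at most $C/\lambda$. Put $a^-=(1-\frac121_\Sigma)a$ and
$a^+=(1+1_\Sigma)a$, so that $(a^+)^-=a$.

\begin{Lemma}\label{LemLayer}
Let $G$ be $\Omega$ or $\Omega'$. Suppose that $\kappa^{-1}\le a\le\kappa$ and
$0\le V\le\kappa\lambda^2$. Then for $\lambda\ge\lambda_0$
\[
\nu_N(G;a,V)\le\nu_D(G;a^-,V)+C\lambda^{d-1},
\]
where $C$ and $\lambda_0$ depend only on $\Omega$ and $\kappa$.
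\end{Lemma}

\begin{proof}
Let $q$ and $q^-$ be the forms with the coefficients $a$ and $a^-$. Put
$\eta=\min(1,\lambda\dist(\cdot,\partial\Omega))$ and
$\Sigma_1=G\cap\{\eta<1\}$. For $u\in H^1(G)$ we have $\eta u\in H^1_0(G)$, and
on $\Sigma_1$
\[
\tfrac12a\nabla(\eta u)\cdot\nabla(\eta\bar u)
\le\tfrac34a\nabla u\cdot\nabla\bar u+\tfrac32\kappa\lambda^2|u|^2 .
\]
Consequently,
\begin{equation}\label{layer}
q^-[\eta u]\le q[u]-\frac1{4\kappa}\int_{\Sigma\cap G}|\nabla u|^2
+\frac52\kappa\lambda^2\int_{\Sigma_1}|u|^2 .
\end{equation}
Flatten the boundary in finitely many charts. For small $\varepsilon$ this
covers $\Sigma_1$, up to a null set, by $O(\varepsilon^{-d}\lambda^{d-1})$
subsets of $\Sigma\cap G$, each a bi-Lipschitz image of a cube of side
$\varepsilon/\lambda$. The bi-Lipschitz constants and the overlap are bounded
independently of $\varepsilon$ and $\lambda$. If $u$ has mean zero on each of
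these sets, the Poincar\'e inequality gives
\[
\lambda^2\int_{\Sigma_1}|u|^2\le C\varepsilon^2\int_{\Sigma\cap G}|\nabla u|^2 .
\]
Fix $\varepsilon$ small. Then \eqref{layer} yields $q^-[\eta u]\le q[u]$ on a
subspace of codimension $O(\lambda^{d-1})$, which proves the lemma.
\end{proof}

We can now finish the proof. It suffices to treat Dirichlet and Neumann
conditions, since every other $N(\lambda)$ lies between these two. Let
$\lambda/2\le\mu\le\lambda$. Put $a=1$ and $V=\mu^2$ on $\Omega'$, and
$V=\lambda^2\rho$ on $\Omega$. For $\sharp\in\{D,N\}$ write
\[
n_\sharp(a)=\nu_\sharp(\Omega;a,V)+\nu_\sharp(\Omega';a,V).
\]
Bracketing gives $n_D\le\nu(\T;\cdot,V)\le n_N$ for each of the coefficients
$a$ and $a^\pm$. We apply Lemma~\ref{LemLayer}, with $2\kappa$ in place of
$\kappa$, to $a^+$ and to $a$. This gives
\[
\nu(\T;a^+,V)-C\lambda^{d-1}\le n_D(a)\le n_N(a)\le\nu(\T;a^-,V)+C\lambda^{d-1}.
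\]
The pairs $(a^\pm,V/\lambda^2)$ satisfy \eqref{ell} with $4\kappa$. Since
$|\Sigma|\le C/\lambda$, their moduli at $t=1/\lambda$ are at most
$C\omega(1/\lambda)$, and their Weyl terms differ from that of
$(a,V/\lambda^2)$ by $O(\lambda^{d-1})$. So Proposition~\ref{PropTorus}
evaluates both ends of the last chain. In terms of the remainders
\[
R(\lambda)=\nu_\sharp(\Omega;a,\lambda^2\rho)-\cW\lambda^d,\qquad
R'(\mu)=\nu_\sharp(\Omega';1,\mu^2)-L^\cl_{0,d}|\Omega'|\mu^d,
\]
we obtain
\[
|R(\lambda)+R'(\mu)|\le C\lambda^d\omega(1/\lambda)
\qquad\text{for }\lambda\ge\lambda_0,\quad\lambda/2\le\mu\le\lambda .
\]
We use this for the pairs $(\lambda,\lambda/2)$ and $(\lambda/2,\lambda/2)$ and
subtract. The unknown term $R'(\lambda/2)$ cancels, so
\[
|R(\lambda)-R(\lambda/2)|\le C\lambda^d\omega(1/\lambda)
\qquad\text{for }\lambda\ge2\lambda_0 .
\]
On $[0,2\lambda_0]$ the function $R$ is bounded in terms of $\Omega$ and
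$\kappa$, by comparison with the Neumann Laplacian. Iterating, and using
$\omega(2^k/\lambda)\le2^k\omega(1/\lambda)$, we find
\[
|R(\lambda)|\le C+C\lambda^d\omega(1/\lambda)\sum_{k\ge0}2^{-k(d-1)} .
\]
The series converges because $d\ge2$, and $\lambda^d\omega(1/\lambda)\ge1$ for
$\lambda\ge1$. Theorem~\ref{Main} is proved.\hfill$\square$

\begin{thebibliography}{ELW}

\bibitem[AFP]{AFP} L.~Ambrosio, N.~Fusco, D.~Pallara, \emph{Functions of
Bounded Variation and Free Discontinuity Problems}, Oxford University Press,
2000.

\bibitem[At]{At} F.~V.~Atkinson, \emph{Discrete and Continuous Boundary
Problems}, Academic Press, 1964.

\bibitem[Av]{Av} V.~G.~Avakumovi\'c, \"Uber die Eigenfunktionen auf
geschlossenen Riemannschen Mannigfaltigkeiten, \emph{Math. Z.} \textbf{65}
(1956), 327--344.

\bibitem[BS]{BS} M.~Sh.~Birman, M.~Z.~Solomyak, Spectral asymptotics of
nonsmooth elliptic operators I, \emph{Trudy Moskov. Mat. Obshch.} \textbf{27}
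(1972), 3--52.

\bibitem[Bo]{Bo} G.~Boole, On the comparison of transcendents, with certain
applications to the theory of definite integrals, \emph{Phil. Trans. R. Soc.
London} \textbf{147} (1857), 745--803.

\bibitem[BI]{BI} M.~Bronstein, V.~Ivrii, Sharp spectral asymptotics for
operators with irregular coefficients I. Pushing the limits, \emph{Comm. Partial
Differential Equations} \textbf{28} (2003), 83--102.

\bibitem[Bu]{Bu} U.~Bunke, A $K$-theoretic relative index theorem and
Callias-type Dirac operators, \emph{Math. Ann.} \textbf{303} (1995), 241--279.

\bibitem[Co]{Co} R.~Courant, \"Uber die Eigenwerte bei den
Differentialgleichungen der mathematischen Physik, \emph{Math. Z.} \textbf{7}
(1920), 1--57.

\bibitem[ELW]{ELW} P.~Exner, H.~Linde, T.~Weidl, Lieb--Thirring inequalities
for geometrically induced bound states, \emph{Lett. Math. Phys.} \textbf{70}
(2004), 83--95.

\bibitem[FL]{FL} R.~L.~Frank, S.~Larson, Riesz means asymptotics for Dirichlet
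and Neumann Laplacians on Lipschitz domains, \emph{Invent. Math.} \textbf{241}
(2025); arXiv:2407.11808.

\bibitem[H\"o]{Ho} L.~H\"ormander, The spectral function of an elliptic
operator, \emph{Acta Math.} \textbf{121} (1968), 193--218.

\bibitem[Iv1]{Iv} V.~Ivrii, Sharp spectral asymptotics for operators with
irregular coefficients, \emph{Internat. Math. Res. Notices} (2000), no.~22,
1155--1166.

\bibitem[Iv2]{Iv2} V.~Ivrii, 100 years of Weyl's law, \emph{Bull. Math. Sci.}
\textbf{6} (2016), 379--452.

\bibitem[LW]{LW} A.~Laptev, T.~Weidl, Sharp Lieb--Thirring inequalities in high
dimensions, \emph{Acta Math.} \textbf{184} (2000), 87--111.

\bibitem[Le]{Le} B.~M.~Levitan, On the asymptotic behavior of the spectral
function of a self-adjoint differential equation of the second order,
\emph{Izv. Akad. Nauk SSSR Ser. Mat.} \textbf{16} (1952), 325--352.

\bibitem[Mi1]{Mi} S.~Mikkelsen, Optimal semiclassical spectral asymptotics for
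differential operators with non-smooth coefficients, \emph{J. Pseudo-Differ.
Oper. Appl.} \textbf{15} (2024).

\bibitem[Mi2]{Mi2} S.~Mikkelsen, Sharp semiclassical spectral asymptotics for
Schr\"odinger operators with non-smooth potentials, arXiv preprint, 2023.

\bibitem[Mu]{Mu} J.~R.~Munkres, \emph{Elementary Differential Topology}, Annals
of Mathematics Studies 54, Princeton University Press, 1966.

\bibitem[NS]{NS} Yu.~Netrusov, Yu.~Safarov, Weyl asymptotic formula for the
Laplacian on domains with rough boundaries, \emph{Comm. Math. Phys.}
\textbf{253} (2005), 481--509.

\bibitem[Pu]{Pu} A.~B.~Pushnitski, A representation for the spectral shift
function in the case of perturbations of fixed sign, \emph{St. Petersburg Math.
J.} \textbf{9} (1998), 1181--1194.

\bibitem[Se]{Se} R.~Seeley, An estimate near the boundary for the spectral
function of the Laplace operator, \emph{Amer. J. Math.} \textbf{102} (1980),
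869--902.

\bibitem[Zi]{Zi} L.~Zielinski, Sharp spectral asymptotics and Weyl formula for
elliptic operators with non-smooth coefficients, \emph{Math. Phys. Anal. Geom.}
\textbf{2} (1999), 291--321.

\end{thebibliography}

\end{document}
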